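# Explicit upper bounds for nodal sets on smooth and Denjoy–Carleman manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the nodal set of a Laplace eigenfunction on a closed $n$-manifold with a smooth, or merely Lipschitz, metric has measure at most $C_\varepsilon\lambda^{(n-1)/2+\varepsilon}$. This replaces the unspecified exponent in Logunov's bound by an explicit one. For Gevrey, quasianalytic and general Denjoy–Carleman metrics we obtain explicit exponents that improve those of Hezari and Li. The main tool is a new moment inequality for doubling indices.

## 1. Introduction

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge2$. Let $e_\lambda\not\equiv0$ be a real solution of $-\Delta_g e_\lambda=\lambda e_\lambda$ with $\lambda\ge1$, and let $Z_\lambda$ be its zero set.

A *weight sequence* is a nondecreasing, logarithmically convex sequence $\mathcal M=(\mathcal M_k)$ with $\mathcal M_0=1$. The Denjoy–Carleman class $C^{\mathcal M}$ consists of the smooth functions that locally satisfy $|\partial^\alpha f|\le C^{|\alpha|+1}|\alpha|!\,\mathcal M_{|\alpha|}$. The manifold is of class $C^{\mathcal M}$ if its transition maps and metric coefficients are. The Gevrey class $G^s$ corresponds to $\mathcal M_k=(k!)^{s-1}$. For real $k\ge1$ put
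$$\omega(k)=\mathcal M_{\lceil k\rceil}^{1/\lceil k\rceil}.$$
This function is nondecreasing and at least $1$.

### 1.1. Previous results

Yau conjectured that $\mathcal H^{n-1}(Z_\lambda)\asymp\sqrt\lambda$. Donnelly and Fefferman [DF] proved this for analytic metrics, and Logunov [Lo2] proved the lower bound for smooth metrics.

Recent preprints of OpenAI prove the upper bound on smooth surfaces [OA1] and disprove it for smooth metrics in dimensions $n\ge3$ [OA2]. For $n\ge5$ the nodal measure can even exceed $\lambda^{1/2+\varepsilon_0}$ [OA3]. For $n\ge3$ the problem is therefore to find the correct growth rate.

For smooth metrics and $n\ge3$, the best previous upper bound we know of is Logunov's $C\lambda^{\alpha_n}$ [Lo1], with an unspecified exponent $\alpha_n$. Hezari [He] proved the bound $C\lambda^{s/2}$ for $G^s$ metrics and also treated quasianalytic metrics.

Li [Li, Theorem 2.3] improved Hezari's results. For weights of moderate growth, meaning $\mathcal M_{j+k}\le C^{j+k}\mathcal M_j\mathcal M_k$, Li proved
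$$\mathcal H^{n-1}(Z_\lambda)\le C\lambda^{p/2}\sup_{1\le k\le\sqrt\lambda}\frac{\omega(k)^\theta}{k^{p-1}}\tag{1.1}$$
whenever $p\ge1$, $0\le\theta\le1$ and
$$B_0^{\theta}\ge\tfrac12+\big(B_0-\tfrac12\big)(1+c_0)^{-p}.\tag{1.2}$$
Here $B_0$ and $c_0$ are the unspecified constants of Logunov's cube-counting theorem [Lo1, Theorem 5.1] in dimension $n+1$.

### 1.2. New results

**Theorem 1.** *Let $g$ be a smooth, or merely Lipschitz, metric. For every $\varepsilon>0$,*
$$\mathcal H^{n-1}(Z_\lambda)\le C(M,g,\varepsilon)\,\lambda^{\frac{n-1}{2}+\varepsilon}.$$

**Theorem 2.** *Let $(M,g)$ be of class $C^{\mathcal M}$ for any weight sequence $\mathcal M$. Let $p\ge1$ and $0\le\theta\le1$ satisfy*
$$p>\frac{(1-\theta)(n-1+\theta)}{1+\theta}.\tag{1.3}$$
*Then, with $C$ independent of the eigenfunction,*
$$\mathcal H^{n-1}(Z_\lambda)\le C\lambda^{p/2}\sup_{1\le k\le C\sqrt\lambda}\frac{\omega(k)^\theta}{k^{p-1}}.$$
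*If $\mathcal M$ has moderate growth, then (1.1) holds.*

For $s\ge1$ let $\theta_{n,s}\in[0,1)$ be the nonnegative root of
$$s\,\theta(1+\theta)=(n-2)(1-\theta).$$

**Corollary 3.**

*(a) If $(M,g)$ is of class $G^s$ with $s>1$, then $\mathcal H^{n-1}(Z_\lambda)\le C\lambda^{p/2}$ for every $p>1+(s-1)\theta_{n,s}$. For $n\ge3$ one may in particular take $p=\frac{s(n-1)}{s+n-2}$.*

*(b) If $(M,g)$ is of class $C^{\mathcal M}$, then $\mathcal H^{n-1}(Z_\lambda)\le C\sqrt\lambda\,\omega(C\sqrt\lambda)^\theta$ for every $\theta>\theta_{n,1}$. For the quasianalytic weights $\mathcal M_k=(\log(k+e))^{\beta k}$, $0<\beta\le1$, this gives $C\sqrt\lambda\,(\log(\lambda+e))^{\beta\theta}$.*

In dimension three, for example, the bounds are:

| Metric | Upper bound |
|---|---|
| smooth or Lipschitz | $\lambda^{1+\varepsilon}$ |
| Gevrey $G^2$ | $\lambda^{0.641}$ |
| $\mathcal M_k=(\log(k+e))^{k}$ | $\sqrt\lambda\,(\log(\lambda+e))^{\sqrt2-1+\varepsilon}$ |

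We do not claim that these exponents are optimal. For smooth surfaces, [OA1] is stronger.

**Comparison with (1.2).** Condition (1.2) implies $B_0^\theta\ge B_0(1+c_0)^{-p}$, that is,
$$p\ge(1-\theta)\frac{\log B_0}{\log(1+c_0)}.$$
The constants produced by Logunov's proof in dimension $d=n+1$ satisfy $B_0\ge3$ and $c_0<1/d$. Indeed, $c_0$ is at most the gain $c$ in his simplex lemma. The barycentre of a simplex lies within $\operatorname{diam}/(d+1)$ of each facet. In the notation of [Lo1, §2] this forces $c_1\le\frac1{2(d+1)}$, and then $c\le c_2\le c_1/\log2<1/d$.

For these constants, (1.2) requires $p\ge(n+1)(1-\theta)$, whereas (1.3) holds as soon as $p>(n-1)(1-\theta)$. Since (1.3) is an open condition, all the exponents in [Li, Theorems 2.1–2.3] are strictly lowered, in every dimension.

### 1.3. Method

When the doubling index $N$ of a solution $u$ tends to infinity, the functions $N^{-1}\log|u|$ have limiting profiles. By a Carleman estimate, these are viscosity subsolutions of a degenerate inequality that comes from Hörmander's pseudoconvexity condition [Hö, Ch. VIII].

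Logarithmic profiles are used in [OA1], where they are subharmonic because $n=2$. For $n\ge3$ they need not be subharmonic, and the counterexamples of [OA2] exploit this freedom.

Our main new step is Proposition 4, a moment inequality for profiles in every dimension. It replaces Logunov's simplex and hyperplane lemmas. The local estimate in Section 4 and the weighted stopping tree in Section 5 are adapted from [Li].

### 1.4. Notation and standard facts

Write $B_r=B(0,r)\subset\mathbb R^n$. For $0<\eta\le\frac12$ and $\mu\ge0$, let $\mathcal S(\eta,\mu)$ be the set of bounded real weak solutions $u\not\equiv0$ in $B_8$ of equations
$$Lu:=\operatorname{div}(A\nabla u)+\mu^2wu=0,\qquad \|A-I\|_{C^{0,1}(B_8)}+\|w-1\|_{C^{0,1}(B_8)}\le\eta,\tag{1.4}$$
where $A$ and $w$ are real and $A$ is symmetric. Such solutions lie in $C^1\cap H^2_{\rm loc}$ and have no zeros of infinite order [GL].

If $B(x,8r)\subset B_8$, then $u(x+r\,\cdot)\in\mathcal S(\eta,r\mu)$, and we put
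$$N_u(x,r)=\log\frac{\sup_{B(x,8r)}|u|}{\sup_{B(x,r)}|u|}.$$

We use three known facts. In (F1) and (F2), $u\in\mathcal S(\frac12,\mu)$ and $b\ge\max\{1,\mu,N_u(0,1)\}$.

**(F1)** For $x\in B_2$ and $0<\rho<1$ we have $\sup_{B(x,\rho)}|u|\ge e^{-C(n,\rho)b}\sup_{B_8}|u|$. This is the three-ball inequality for Lipschitz coefficients [GL, ARRV], applied along a chain of balls to $e^{\mu x_{n+1}}u(x)$.

**(F2)** We have $\mathcal H^{n-1}(\{u=0\}\cap B_1)\le C(n,b)$; see [HS, HL, NV]. We need no information about the dependence on $b$.

**(F3)** If $g$ is smooth, then $\sup_{2B}|e_\lambda|\le e^{C\sqrt\lambda}\sup_B|e_\lambda|$ for all geodesic balls $B$ [DF]. For Lipschitz $g$ we only use that $\sup_M|e_\lambda|\le e^{C_U\sqrt\lambda}\sup_U|e_\lambda|$ for each fixed nonempty open set $U$. This follows from the same chain of balls as (F1).

## 2. A moment inequality for profiles

A *profile* is an upper semicontinuous function $\phi:B_8\to[-\infty,0]$ with $\max_{\overline B_1}\phi\ge-1$ and the following property.

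**(H)** Suppose that $\psi$ is smooth near $y$, that $\phi-\psi$ has a finite local maximum at $y$, and that $\nabla\psi(y)\ne0$. Put $\nu=\nabla\psi(y)/|\nabla\psi(y)|$ and $H=D^2\psi(y)$. Then
$$H(\nu,\nu)+\max_{\xi\perp\nu,\ |\xi|=1}H(\xi,\xi)\ge0.\tag{2.1}$$

The same conclusion follows when $\psi$ only has a second-order Taylor expansion at $y$. To see this, apply (H) to the Taylor polynomial plus $\varepsilon|\cdot-y|^2$ and let $\varepsilon\to0$.

For a profile $\phi$ define
$$\Phi(x,r)=\max_{\overline B(x,r)}\phi,\qquad F(x,r)=r\,\partial_r^+\Phi(x,r).$$
Step 1 below shows that $F$ is well defined. Put
$$d(x,r)=2-|x|-r,\qquad\Omega=\{(x,r):r>0,\ d(x,r)>0\}.$$

**Proposition 4.** *Suppose that*
$$0<t<2,\qquad p>\frac{t(n-t)}{2-t}.\tag{2.2}$$
*Then every profile satisfies*
$$\iint_\Omega F^p\,d^2\,r^{-t-1}\,dx\,dr\le C(n,p,t).$$

Note that (2.2) implies $p>t$. The profile $\log_8\big(\sqrt{x_1^2+x_2^2}/8\big)$ shows that $t<2$ and $p>t$ are both necessary.

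The idea is that $F$ decays as $r$ decreases, unless $x$ is close to a focal point of a level set of $\phi$. A change of variables shows that this is rare.

*Proof.*

**Step 1: convexity in $\log r$.** Let $|x|<2$ and $0<r_1<r_2\le5$. Let $\ell$ be an affine function of positive slope with $\ell(\log r_i)>\Phi(x,r_i)$ for $i=1,2$. For small $\varepsilon>0$, the function
$$f(s)=\ell(s)+\varepsilon(s-\log r_1)(\log r_2-s)$$
has $f'>0$ and $f''<0$ on $[\log r_1,\log r_2]$.

For $\psi(y)=f(\log|y-x|)$, the left side of (2.1) equals $f''/|y-x|^2<0$. The function $\phi-\psi$ is negative on the boundary of the annulus $r_1\le|y-x|\le r_2$. By (H) it is therefore negative inside. Letting $\varepsilon\to0$ gives $\Phi(x,r)\le\ell(\log r)$ on $[r_1,r_2]$.

Since $\Phi(x,\cdot)$ is nondecreasing, we may let $\ell(\log r_i)\downarrow\Phi(x,r_i)$. We also have $\Phi(x,3)\ge-1$ and $\Phi(x,5)\le0$. It follows that $\Phi(x,\cdot)$ is finite and convex in $\log r$ on $(0,5]$. Hence $F$ is nondecreasing in $r$, and on $\Omega$
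$$0\le F\le 1/\log(5/3)<2.$$

**Step 2: semiconvexity.** Let $(x,r)\in\Omega$, and let $y$ maximize $\phi$ on $\overline B(x,r)$. Choose $c$ with $|c-x|=r/2$ and $y\in\overline B(c,r/2)$. Then $\Phi(c,r/2)=\Phi(x,r)$.

If $|x'-x|<r/8$ and $|r'-r|<r/8$, inclusion of balls and Step 1 give
$$\Phi(x',r')\ge\Phi(c,r'-|x'-c|)\ge\Phi(x,r)+F(c,r/2)\log\frac{r'-|x'-c|}{r/2}.\tag{2.3}$$
The right side is smooth in $(x',r')$, equals $\Phi$ at $(x,r)$, and has Hessian $O(r^{-2})$. So $\Phi$ is locally semiconvex in $\Omega$.

At a point where $\Phi$ is differentiable, (2.3) shows that
$$\nabla_x\Phi=G\nu,\qquad \partial_r\Phi=G=F/r,\qquad\text{where }\nu=\frac{c-x}{|c-x|}.$$
If $G>0$, every maximizer lies on the sphere $\partial B(x,r)$, since otherwise $\Phi(x,\cdot)$ would be constant just to the left of $r$. Then $c=(x+y)/2$. So the maximizer is unique and equals $y=x+r\nu$, with $\nu=\nabla_x\Phi/|\nabla_x\Phi|$.

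By Alexandrov's theorem [V, Theorem 14.25], at almost every point $\Phi$ has a second-order Taylor expansion, and $\nabla\Phi$ is differentiable relative to its domain, with derivative the same Hessian. Let $E\subset\{F>0\}$ be a Borel set of such points that has full measure in $\{F>0\}$.

On $E$, let $S$ be the symmetric operator on $\nu^\perp$ given by the quadratic form $(r/G)D_x^2\Phi$. Let $K_1\ge\dots\ge K_{n-1}$ be its eigenvalues, and put
$$K=\max\{K_1,0\},\qquad z=\frac K{1+K}\in[0,1).$$

**Step 3: pointwise inequalities.** We claim that on $E$
$$K_i\ge-1,\qquad r\,\partial_rF\ge(1-z)F.\tag{2.4}$$

We always have $\phi(y')\le\Phi(x',|y'-x'|)$, with equality at $x'=x$, $y'=y$. Take $y'=y+h\nu+\xi$ and $x'=x+\zeta$, with $\xi,\zeta\perp\nu$. Up to third-order terms,
$$|y'-x'|=r+h+\frac{|\xi-\zeta|^2}{2r}.$$
Therefore
$$\begin{aligned}\phi(y+h\nu+\xi)\le{}&\phi(y)+Gh+\tfrac12\Phi_{rr}h^2+h\,\nabla_x\Phi_r\cdot\zeta\\&+\frac G{2r}\big(|\xi-\zeta|^2+S\zeta\cdot\zeta\big)+o(h^2+|\xi|^2+|\zeta|^2).\end{aligned}$$

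Taking $h=0$ and $\xi=0$ gives $K_i\ge-1$.

Next take $\zeta=\xi/(1+K)$. Then $|\xi-\zeta|^2+S\zeta\cdot\zeta\le z|\xi|^2$. The right side is now a test function for $\phi$ at $y$ with gradient $G\nu\ne0$. By (H), $\Phi_{rr}+Gz/r\ge0$. Since $r\partial_rF=F+r^2\Phi_{rr}$, this proves (2.4).

**Step 4: shrinking balls towards their maximizers.** Fix $0<\sigma<1$ and define $T:E\to\Omega$ by
$$T(x,r)=\big(x+(1-\sigma)r\nu,\ \sigma r\big).$$
Then $d\circ T\ge d$.

For $P\in E$, the closed ball described by $TP$ lies in the ball described by $P$ and touches its boundary at $y$. So $y$ is also the unique maximizer in the smaller ball. Thus $TP$ determines $y$, $\nu$ and $P$, and $T$ is injective.

By inclusion of balls, $\Phi(TP+v)\le\Phi(P+v)$ for all small $v\in\mathbb R^{n+1}$, with equality at $v=0$. Hence
$$\nabla\Phi(TP)=\nabla\Phi(P)\quad\text{whenever $\Phi$ is differentiable at }TP.\tag{2.5}$$

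The map $T$ is differentiable relative to $E$ at every point of $E$. So $E$ is a countable union of Borel sets on which $T$ is Lipschitz. The matrix $rD_x\nu$ has range in $\nu^\perp$ and restricts to $S$ there. Thus the Jacobian of $T$ is
$$J=\sigma\prod_{i=1}^{n-1}\big(1+(1-\sigma)K_i\big)\ge\sigma^n>0.$$
Where $z>0$, (2.4) gives the better bound
$$J\ge\sigma^{n-1}\big(1+(1-\sigma)K\big)=\sigma^{n-1}\,\frac{1-\sigma z}{1-z}.\tag{2.6}$$
By the area formula and injectivity,
$$\int_E(f\circ T)\,J\le\int_\Omega f\qquad\text{for all Borel }f\ge0.\tag{2.7}$$

In particular, preimages of null sets under $T$ are null. Together with (2.5), this shows that $TP\in E$ and $\nu(TP)=\nu(P)$ for almost every $P\in E$.

Differentiate the last identity at a density point of the set where it holds, and restrict to $\nu^\perp$. This gives
$$S(TP)\big(I+(1-\sigma)S(P)\big)=\sigma S(P).$$
So $K_i\circ T=\sigma K_i/(1+(1-\sigma)K_i)$. Consequently, almost everywhere on $E$,
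$$z\circ T=\sigma z,\qquad F\circ T=\sigma F.\tag{2.8}$$

**Step 5: two integral inequalities.** Put $q=p-t>0$. For $\varepsilon>0$ let
$$\rho(r)=\Big(\frac r{r+\varepsilon}\Big)^2,\qquad\kappa(r)=\frac{r\rho'(r)}{\rho(r)}\in(0,2).$$
Let $\mathfrak m$ be the measure on $\Omega$ with density $F^p\,d^2\,r^{-t-1}\rho$. It is carried by $E$, and it is finite because $t<2$.

Apply (2.7) with $f$ equal to $(1-z)\mathbf 1_{E\cap\{z>0\}}$ times this density. By (2.6), (2.8) and $d\circ T\ge d$,
$$\int_{z>0}\sigma^{q+n-2}\,\frac{\rho(\sigma r)}{\rho(r)}\,\frac{(1-\sigma z)^2}{1-z}\,d\mathfrak m\le\int_{z>0}(1-z)\,d\mathfrak m.$$
On the left, use $(1-\sigma z)^2/(1-z)\ge1-z+2(1-\sigma)z$. Subtract the right side, divide by $1-\sigma$, and let $\sigma\uparrow1$. The difference quotients are uniformly bounded, so
$$\int_{z>0}\big[2z-(q+n-2+\kappa)(1-z)\big]\,d\mathfrak m\le0.$$
This yields the first inequality:
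$$(q+n)\int z\,d\mathfrak m\le\int(q+n-2+\kappa)\,d\mathfrak m.\tag{2.9}$$

For the second, fix $x$. The function $W=r^{-t}\rho\,d^2$ is nonnegative and absolutely continuous on $[0,2-|x|]$, and it vanishes at both ends. The function $F^p$ is bounded and nondecreasing in $r$, so the singular part of its derivative is nonnegative. By (2.4), for almost every $x$,
$$-\int F^p\,\partial_rW\,dr\ge\int W\,\partial_r(F^p)\,dr\ge p\int(1-z)F^pW\,\frac{dr}r.$$
Now $-r\partial_rW=(t-\kappa+2r/d)W$. Integrating in $x$ and applying the Cauchy–Schwarz inequality gives
$$\int(q+\kappa-pz)\,d\mathfrak m\le2\int\frac rd\,d\mathfrak m\le2\,\mathfrak m(\Omega)^{1/2}\Big(2^p\iint_\Omega r^{1-t}\,dx\,dr\Big)^{1/2}.\tag{2.10}$$
The last integral is finite because $t<2$.

Insert (2.9) into (2.10). Since $p=q+t<q+n$, the terms containing $\kappa$ have a nonnegative sum and can be dropped. We obtain
$$\Big(q-p\,\frac{q+n-2}{q+n}\Big)\mathfrak m(\Omega)\le C\,\mathfrak m(\Omega)^{1/2}.$$
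The coefficient on the left equals
$$\frac{(2-t)p-t(n-t)}{q+n},$$
which is positive by (2.2). So $\mathfrak m(\Omega)\le C(n,p,t)$, uniformly in $\varepsilon$. Monotone convergence as $\varepsilon\to0$ completes the proof. ∎

For $0<\delta\le1/25$, fix a maximal $\delta$-separated set $\mathcal N_\delta\subset\overline B_1$. The balls $B(a,\delta)$ with $a\in\mathcal N_\delta$ cover $\overline B_1$, and $\#\mathcal N_\delta\le(3/\delta)^n$.

**Corollary 5.** *Under (2.2) there is $C_1=C_1(n,p,t)$ such that every profile satisfies*
$$\sum_{a\in\mathcal N_\delta}\big(\Phi(a,8\delta)-\Phi(a,\delta/2)\big)^p\le C_1\delta^{t-n}.$$

*Proof.* The sets $B(a,\delta/4)\times(9\delta,10\delta)$ are disjoint, and $d\ge1/2$ on them. For $(x,r)$ in such a set,
$$\Phi(a,8\delta)-\Phi(a,\delta/2)\le\Phi(x,9\delta)-\Phi(x,\delta/4)\le F(x,r)\log36.$$
Raise this to the power $p$, integrate against $r^{-t-1}dx\,dr$, sum over $a$, and apply Proposition 4. ∎

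## 3. From solutions to profiles

We need a Carleman estimate of Hörmander type that is uniform in the coefficients and in $\mu$.

**Lemma 6.** *Let $\psi$ be smooth near $y\in B_8$ with $\nabla\psi(y)\neq0$, and suppose that (2.1) fails. Then there are $\eta_0,c>0$ and a ball $V\subset B_8$ centred at $y$ with the following property. If $L$ is as in (1.4) with $\eta\le\eta_0$, and $\tau\ge(1+\mu)/\eta_0$, then*
$$\|e^{-\tau\psi}Lf\|_2^2\ge c\,\tau^3\|e^{-\tau\psi}f\|_2^2$$
*for all real $f\in H^2$ with compact support in $V$.*

*Proof.* Write $\nabla\psi(y)=G\nu$ and $H=D^2\psi(y)$. Choose $a$ with
$$\max_{\xi\perp\nu,\ |\xi|=1}H(\xi,\xi)<a<-H(\nu,\nu).$$
Then choose $R>0$ so that $a|\xi|^2-H(\xi,\xi)+RG^2(\nu\cdot\xi)^2$ is positive definite on $\mathbb R^n$. Put
$$\gamma=\operatorname{tr}H-2a,\qquad X=A\nabla\psi,\qquad Q=X\cdot\nabla\psi+\mu^2w/\tau^2.$$

By density we may assume that $f$ is smooth. With $v=e^{-\tau\psi}f$,
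$$e^{-\tau\psi}Lf=L_1v+\tau L_2v+\tau(\operatorname{div}X-\gamma)v,$$
where
$$L_1v=\operatorname{div}(A\nabla v)+\tau^2Qv,\qquad L_2v=2X\cdot\nabla v+\gamma v.$$
Integration by parts, with summation over repeated indices, gives
$$\begin{aligned}\langle L_1v,L_2v\rangle={}&\int\big[-2A_{ij}(\partial_iX_k)v_jv_k+\big(\partial_k(A_{ij}X_k)-\gamma A_{ij}\big)v_iv_j\big]\\&+\tau^2\int\big[\gamma Q-\operatorname{div}(QX)\big]v^2.\end{aligned}$$

As $V$ shrinks and $\eta_0\to0$, we have, uniformly in $L^\infty(V)$,
$$A\to I,\quad\nabla A\to0,\quad X\to G\nu,\quad DX\to H,\quad Q\to G^2,\quad\nabla Q\to2GH\nu.$$
So, up to an error $o(1)(\|\nabla v\|_2^2+\tau^2\|v\|_2^2)$, the inner product equals
$$2\int\big[a|\nabla v|^2-H(\nabla v,\nabla v)\big]+2\tau^2G^2\big(-a-H(\nu,\nu)\big)\int v^2.$$
Also $\|L_2v\|_2^2\ge2\|X\cdot\nabla v\|_2^2-\gamma^2\|v\|_2^2$. For $V$ and $\eta_0$ small enough, the choices of $a$ and $R$ give
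$$\langle L_1v,L_2v\rangle+R\|L_2v\|_2^2\ge c'\tau^2\|v\|_2^2$$
with $c'>0$. If also $\tau\ge2R$, then
$$\|L_1v+\tau L_2v\|_2^2\ge2\tau\langle L_1v,L_2v\rangle+\tau^2\|L_2v\|_2^2\ge2c'\tau^3\|v\|_2^2.$$
The remaining term $\tau(\operatorname{div}X-\gamma)v$ has norm $O(\tau)\|v\|_2$. It is absorbed after decreasing $\eta_0$. ∎

**Lemma 7.** *Let $u_j\in\mathcal S(\eta_j,\mu_j)$ with $\eta_j\to0$ and $\sup_{B_8}|u_j|=1$. Let*
$$\tau_j\ge\max\{N_{u_j}(0,1),(1+\mu_j)/\eta_j\},\qquad f_j=\tau_j^{-1}\log|u_j|.$$
*Then, along a subsequence, there is a profile $\phi$ such that*
$$\limsup_j\,\sup_Yf_j\le\max_Y\phi,\qquad\liminf_j\,\sup_Uf_j\ge\sup_U\phi\tag{3.1}$$
*for all compact $Y\subset B_8$ and all open $U\subset B_8$.*

*Proof.* Pass to a subsequence along which $\sup_Bf_j$ converges to some $\ell(B)\in[-\infty,0]$ for every open ball $B\subset B_8$ with rational centre and radius. Define
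$$\phi(y)=\inf_{B\ni y}\ell(B).$$
This function is upper semicontinuous. The first inequality in (3.1) follows from a finite cover of $Y$, and the second is immediate. Since $\sup_{B_1}f_j\ge-1$, we get $\max_{\overline B_1}\phi\ge-1$.

Suppose that (H) fails for some $\psi$ at $y$. Add $|\cdot-y|^4$ and a constant to $\psi$, so that $\phi-\psi$ has the strict local maximum $0$ at $y$. Choose $r$ so that $\overline B(y,5r)$ lies in the ball $V$ of Lemma 6 and $\phi<\psi$ on $\overline B(y,5r)\setminus\{y\}$.

Cover the annulus $r\le|x-y|\le4r$ by finitely many sufficiently small rational balls. This gives $a>0$ such that, for large $j$,
$$e^{-\tau_j\psi}|u_j|\le e^{-a\tau_j}\quad\text{on the annulus}.$$

On a ball of radius $1/\tau_j$, the weight $e^{-\tau_j\psi}$ varies by a bounded factor. The equation rescaled to such a ball has uniformly controlled coefficients, because $\mu_j\le\tau_j$. So the interior gradient estimate gives
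$$e^{-\tau_j\psi}|\nabla u_j|\le C\tau_je^{-a\tau_j}\quad\text{for }2r\le|x-y|\le3r.$$

Apply Lemma 6 to $\chi u_j$, where $\chi\in C_c^\infty(B(y,3r))$ equals $1$ on $B(y,2r)$. This gives
$$\|e^{-\tau_j\psi}u_j\|_{L^2(B(y,2r))}\le Ce^{-a\tau_j}.$$
The local $L^2$–$L^\infty$ estimate on balls of radius $1/\tau_j$ now yields $e^{-\tau_j\psi}|u_j|\le C\tau_j^{n/2}e^{-a\tau_j}$ on $B(y,r)$. Hence $\phi(y)\le\psi(y)-a$, a contradiction. ∎

**Proposition 8 (moments of doubling indices).** *Assume (2.2), and put $C_2=C_1+1$. For every $0<\delta\le1/25$ there is $\eta\in(0,\delta]$ such that*
$$\sum_{a\in\mathcal N_\delta}N_u(a,\delta)^p\le C_2\,\delta^{t-n}\,\tau^p$$
*whenever $u\in\mathcal S(\eta,\mu)$ and $\tau\ge\max\{N_u(0,1),(1+\mu)/\eta\}$.*

*Proof.* Otherwise there are counterexamples $u_j,\tau_j$ with $\delta$ fixed and $\eta_j\to0$. Normalize them and apply Lemma 7. By (3.1), for each of the finitely many points $a$,
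$$\limsup_j\frac{N_{u_j}(a,\delta)}{\tau_j}\le\Phi(a,8\delta)-\Phi(a,\delta/2).$$
This contradicts Corollary 5. ∎

The constant $C_2$ does not depend on $\delta$. Taking $t$ close to $2$ shows that only $O(\delta^{-(n-2)-\varepsilon})$ of the small balls keep a fixed fraction of a large doubling index. The count in [Lo1, Theorem 5.1] is of order $\delta^{-(n-1)}$.

## 4. A linear estimate at small scales

The next lemma is a variant of [Li, Lemmas 3.2–3.3], which draw on [CKL]; see also [He]. We include the proof because we do not assume moderate growth.

**Lemma 9.** *There is $C_3=C_3(n)\ge1$ with the following property. Let $u\in\mathcal S(\frac12,\mu)$ and $b\ge\max\{1,\mu,N_u(0,1)\}$. Suppose that $A$ and $w$ are smooth and that*
$$|\partial^\alpha A|+|\partial^\alpha w|\le|\alpha|!\quad\text{in }B_8\quad\text{for }1\le|\alpha|\le C_3b.$$
*Then $\mathcal H^{n-1}(\{u=0\}\cap B_1)\le C_3b$.*

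*Proof.* Normalize $\sup_{B_8}|u|=1$. All constants below depend only on $n$, and $C_3$ is chosen last.

Let $m\ge b$ be an integer with $l:=m+n\le C_3b$. For $0\le j\le l$ put
$$T_j=\max_{|\alpha|=j}\|\partial^\alpha u\|_{L^2(B_{4-j/l})}.$$
For $|\alpha|=j<l$, differentiating the equation gives
$$\operatorname{div}(A\nabla\partial^\alpha u)=-\operatorname{div}\sum_{0<\gamma\le\alpha}\binom\alpha\gamma\partial^\gamma A\,\nabla\partial^{\alpha-\gamma}u-\mu^2\partial^\alpha(wu).$$
We have $\sum_{|\gamma|=k}\binom\alpha\gamma k!=\binom jkk!\le l^k$ and $\mu\le l$. So Caccioppoli's inequality, between balls whose radii differ by $1/l$, gives
$$T_{j+1}\le C\Big(lT_j+\sum_{k=1}^jl^kT_{j+1-k}+\frac{\mu^2}l\sum_{k=0}^jl^kT_{j-k}\Big)\le C'\sum_{i=0}^jl^{j+1-i}T_i.$$
By induction, $T_j\le((1+C')l)^jT_0$. Sobolev's inequality and Stirling's formula then give $C_4\ge1$ such that
$$\sup_{B_3}|\partial_\xi^mu|\le C_4^m\,m!\qquad\text{for all unit vectors }\xi.\tag{4.1}$$

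Put $\rho=1/(8C_4)$, and let $B=B(x,\rho)$ with $x\in B_1$. Inscribe a regular simplex in $\partial B(x,\rho/2)$. There is $c\in(0,\frac12)$ such that every hyperplane is at distance at least $2c\rho$ from some vertex.

By (F1), there are points $y_0,\dots,y_n\in B$ within $c\rho$ of the respective vertices such that $|u(y_i)|\ge e^{-C_5b}$, where $C_5\ge1$. Take $m=\lceil C_5b\rceil$. This is allowed if $C_3\ge C_5+n+1$.

Suppose that a line through $y_i$ contained $m$ distinct zeros of $u$ in $B$. The Lagrange interpolation remainder and (4.1) would give
$$|u(y_i)|\le(2\rho C_4)^m=4^{-m}<e^{-C_5b},$$
which is false. So every such line contains fewer than $m$ zeros in $B$.

Every zero of $u$ has finite order. Hence the zero set lies in the countable union of the smooth hypersurfaces $\{\partial^\alpha u=0,\ \nabla\partial^\alpha u\ne0\}$. Split it into disjoint Borel pieces lying on these hypersurfaces. This assigns an affine tangent hyperplane to each zero.

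Let $Z_i$ be the set of zeros in $B$ whose hyperplane is at distance at least $c\rho$ from $y_i$. These sets cover $\{u=0\}\cap B$. On $Z_i$, radial projection from $y_i$ to the unit sphere has Jacobian at least $c\rho/(2\rho)^n$ and multiplicity less than $m$. The area formula gives $\mathcal H^{n-1}(Z_i)\le Cm$.

Covering $B_1$ by boundedly many balls $B$ completes the proof. ∎

## 5. Proofs of the main results

### 5.1. Parameters and charts

Let $p\ge1$ and $0\le\theta\le1$ satisfy (1.3). This is the inequality for $p$ in (2.2) at $t=1-\theta$. By continuity, we can choose $t\in(1-\theta,2)$ so that (2.2) holds. Fix $\delta\le1/25$ with
$$(C_2+3^n)\,\delta^t\le\tfrac12\,\delta^{1-\theta}.\tag{5.1}$$
Take $\eta\le\delta$ from Proposition 8, and put $b_*=2/\eta$.

Around any point of $M$, choose coordinates with $g_{ij}(0)=\delta_{ij}$. For a small $r_0>0$ set
$$u(x)=e_\lambda(r_0x),\quad A(x)=(\sqrt{\det g}\,g^{-1})(r_0x),\quad w(x)=\sqrt{\det g}\,(r_0x),\quad\mu=r_0\sqrt\lambda.$$
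If $r_0$ is small enough, independently of $\lambda$, then $u\in\mathcal S(\eta,\mu)$. By (F3), $N_u(0,1)\le C\sqrt\lambda$.

Finitely many of the resulting images of $B_1$ cover $M$, and the Riemannian and Euclidean Hausdorff measures are comparable on them. So it suffices to estimate $\mathcal H^{n-1}(Z\cap B_1)$, where $Z=\{u=0\}$.

### 5.2. The tree

We build a tree whose nodes are triples $(x,r,b)$. The root is $(0,1,b_0)$, where
$$b_0=\max\{N_u(0,1),\,b_*(1+\mu)\}\le C\sqrt\lambda.$$
Every node with $b<b_*$ is terminal, and other nodes may also be declared terminal. A nonterminal node $(x,r,b)$ has the children
$$(x+ra,\ \delta r,\ b_a),\qquad b_a=\max\{N_u(x+ra,\delta r),\ \delta b\},\qquad a\in\mathcal N_\delta.$$
The balls $B(x+ra,\delta r)$ of the children cover $B(x,r)$. By induction, and since $\delta b_*\ge2$, every node satisfies
$$B(x,8r)\subset B_8,\qquad b\ge\max\{1,\ b_*r\mu,\ N_u(x,r)\}.\tag{5.2}$$

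At a nonterminal node, $b\ge\frac12(b_*+b_*r\mu)=(1+r\mu)/\eta$. So Proposition 8 applies to $u(x+r\,\cdot)$ with $\tau=b$. Using $p>t$ and (5.1), we get
$$\sum_ab_a^p\le\big(C_2\delta^{t-n}+3^n\delta^{p-n}\big)b^p\le\tfrac12\,\delta^{-(n-1+\theta)}\,b^p.$$
Therefore
$$\sum_{\text{generation }j}r^{n-1+\theta}\,b^p\le2^{-j}b_0^p\qquad\text{for all }j\ge0.\tag{5.3}$$

### 5.3. Proof of Theorem 1

Take $\theta=0$ and $p=n-1+2\varepsilon$. Let the terminal nodes be exactly those with $b<b_*$.

The points of $B_1$ that lie in no terminal ball are covered by the balls of generation $j$, for every $j$. By (5.3) and $b\ge1$, these points form an $\mathcal H^{n-1}$-null set.

By (5.2) and (F2), each terminal ball satisfies $\mathcal H^{n-1}(Z\cap B(x,r))\le C(n,b_*)r^{n-1}$. Summing with (5.3) gives
$$\mathcal H^{n-1}(Z\cap B_1)\le Cb_0^p\le C\lambda^{\frac{n-1}2+\varepsilon}.\qquad∎$$

### 5.4. Proof of Theorem 2

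The class $C^{\mathcal M}$ contains the analytic functions and, by logarithmic convexity, is closed under composition. So $A$ and $w$ belong to it. After decreasing $r_0$ in Section 5.1, we may assume that
$$|\partial^\alpha A|+|\partial^\alpha w|\le|\alpha|!\,\mathcal M_{|\alpha|}\quad\text{in }B_8\quad\text{for }|\alpha|\ge1.$$

Declare a node terminal if $b<b_*$ or $r\,\omega(C_3b)\le1$. The metric is smooth, so (F3) gives $b\le C\sqrt\lambda$ at every node. Hence the tree is finite, and the terminal balls cover $B_1$.

Every terminal node satisfies
$$\mathcal H^{n-1}(Z\cap B(x,r))\le C\,b\,r^{n-1}.\tag{5.4}$$
If $b<b_*$, this follows from (F2). Otherwise $r^k\mathcal M_k=(r\,\omega(k))^k\le1$ for all integers $1\le k\le C_3b$, and Lemma 9 applies to $u(x+r\,\cdot)$.

The parent of a terminal node is nonterminal. It has radius $r/\delta$, and its third coordinate is at most $b/\delta$. Thus
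$$r^{-1}\le\delta^{-1}\omega(C_3b/\delta).$$
This inequality also holds trivially at the root. Consequently, at every terminal node,
$$b\,r^{n-1}=r^{n-1+\theta}b^p\cdot\frac{r^{-\theta}}{b^{p-1}}\le C\,r^{n-1+\theta}b^p\sup_{1\le k\le C\sqrt\lambda}\frac{\omega(k)^\theta}{k^{p-1}}.$$
Sum (5.4) over the terminal nodes, and use (5.3) and $b_0\le C\sqrt\lambda$. This proves the first assertion.

Under moderate growth, $\mathcal M_{2k}\le C^{2k}\mathcal M_k^2$, so $\omega(2k)\le C\omega(k)$. The supremum can then be restricted to $k\le\sqrt\lambda$ at the cost of a constant, which gives (1.1). ∎

### 5.5. Proof of Corollary 3

For $p=1+(s-1)\theta$, condition (1.3) is equivalent to $s\theta(1+\theta)>(n-2)(1-\theta)$, that is, to $\theta>\theta_{n,s}$.

For $G^s$ we have $\omega(k)\le(2k)^{s-1}$, so the supremum in Theorem 2 is bounded for this $p$. If $n\ge3$, then $\theta=\frac{n-2}{s+n-2}$ is admissible and gives $p=\frac{s(n-1)}{s+n-2}$. This proves (a).

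Taking $s=1$ in the equivalence above gives $p=1$. Then (b) follows from Theorem 2 and the monotonicity of $\omega$. ∎
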